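# Exactly optimal in both worlds: Lai–Robbins regret and the sharp minimax constant from one bandit algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** KL-UCB and its successors attain the exact asymptotic regret of stochastic bandits, but their guarantees require i.i.d. rewards. The known bounds for algorithms that also withstand adversarial rewards lose at least a constant factor in the stochastic case. We show that no loss is necessary. We give an anytime algorithm that attains the Lai–Robbins/Burnetas–Katehakis lower bound on every stochastic instance with rewards in $[0,1]$ and has pseudo-regret $(2+o(1))\sqrt{KT}$ against every adaptive adversary. With a known horizon, it keeps the stochastic guarantee and has adversarial pseudo-regret $(1+o(1))\sqrt{KT}$. We prove a matching lower bound. Hence the minimax pseudo-regret of the $K$-armed bandit against adaptive adversaries is asymptotic to $\sqrt{KT}$, with constant exactly $1$, as $K\to\infty$ and $T/K\to\infty$.

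## 1. Introduction

### 1.1 Setting

There are $K\ge2$ arms. In round $t$ the environment chooses $x_t\in[0,1]^K$, possibly at random and depending on all earlier rewards and actions. The learner simultaneously draws an arm $A_t$ and observes only $x_{t,A_t}$. The pseudo-regret is
$$R_T=\max_i\ \mathbb E\sum_{t=1}^T(x_{t,i}-x_{t,A_t}).$$
Let $R^*(K,T)$ be the infimum over learners of the supremum of $R_T$ over environments.

The environment is *stochastic* if the $x_t$ are i.i.d. Arm $i$ then has law $\nu_i$, mean $\mu_i$ and gap $\Delta_i=\mu^*-\mu_i$, where $\mu^*=\max_i\mu_i$. In this case $R_T=\sum_i\Delta_i\,\mathbb EN_i(T)$, where $N_i(T)$ counts the pulls of arm $i$. For a suboptimal arm $a$, put
$$\mathcal K_a=\inf\{\mathrm{KL}(\nu_a,\nu'):\ \nu'\text{ is a law on }[0,1]\text{ with mean}>\mu^*\},$$
with $\inf\emptyset=\infty$. Every learner whose regret is subpolynomial on all stochastic instances satisfies [1, 2]
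$$\liminf_{T\to\infty}\frac{\mathbb EN_a(T)}{\log T}\ge\frac1{\mathcal K_a}.\tag{1}$$
If $d$ denotes the Bernoulli divergence, then $\mathcal K_a\ge d(\mu_a,\mu^*)$, with equality for Bernoulli arms.

### 1.2 Previous results

**Stochastic rewards.** Garivier and Cappé [3] proved that KL-UCB has $\mathbb EN_a(T)\le(1+o(1))\log T/d(\mu_a,\mu^*)$. Honda and Takemura [4] attained (1) for general bounded rewards. KL-UCB-switch [5] attains (1) together with $O(\sqrt{KT})$ regret over *stochastic* instances. These results give no protection outside the i.i.d. model. Indeed, every deterministic learner has regret at least $T(1-1/K)$ on some reward sequence.

**Adversarial rewards.** The order $R^*(K,T)=\Theta(\sqrt{KT})$ for $T\ge K$ is due to Auer et al. [6] and Audibert and Bubeck [7]. The standard lower bounds have constants $1/20$ [6] and about $0.14$ [8]. The best upper bound we know is $\sqrt{2KT}+48K$, due to Zimmert and Lattimore [9].

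**Both at once.** Bubeck and Slivkins [10] asked for one algorithm that is optimal in both settings. Zimmert and Seldin [11] achieved this up to constants with Tsallis-INF. Its adversarial bound is $2\sqrt{KT}+O(K\log T)$. For a unique optimal arm, its stochastic bound is $(\sum_a1/\Delta_a+28K)\log T+O(1)$. This is at best twice the lower bound, and the ratio is unbounded over instances.

Ito, Tsuchiya and Honda [12] obtained about twice the best bound expressible through gaps and variances, with adversarial regret $O(\sqrt{KT\log T})$. They describe their result as a first step towards robust algorithms that exploit the reward distribution beyond its mean. Recent work such as [13] refines the adversarial guarantee, with stochastic regret $O(\sum_a\log T/\Delta_a)$. To our knowledge, no algorithm was known to attain (1), even for Bernoulli rewards, while having $O(\sqrt T)$ adversarial regret.

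### 1.3 New results

Section 2 defines an algorithm, **Kelly-INF**, in an anytime version and a known-horizon version.

**Theorem 1.**

**(a)** For every stochastic instance, every suboptimal arm $a$ and every $0<\kappa<\mathcal K_a$, there is a constant $C'$ such that both versions satisfy, for all $T$,
$$\mathbb EN_a(T)\le\frac{\log T}{\kappa}+C'.$$
The optimal arm need not be unique.

**(b)** There is a universal constant $C$ such that, for all $K$, $T$ and all environments,
$$R_T\le\begin{cases}2\sqrt{KT}+CK^{0.53}T^{0.47}&\text{(anytime version)},\\[2pt] \sqrt{KT}+CK^{0.53}T^{0.47}&\text{(known-horizon version)}.\end{cases}$$

**Theorem 2.** For all $K\ge2$ and $T\ge1$,
$$R^*(K,T)\ge\Big(1-7\max\big\{K^{-1/3},(K/T)^{1/5}\big\}\Big)\sqrt{KT}.$$

**Corollary.** As $K\to\infty$ and $T/K\to\infty$, we have $R^*(K,T)\sim\sqrt{KT}$. Known-horizon Kelly-INF attains this value, and on every stochastic instance it also satisfies
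$$\lim_{T\to\infty}\frac{R_T}{\log T}=\sum_{a:\Delta_a>0}\frac{\Delta_a}{\mathcal K_a}.$$

The restriction to pseudo-regret is necessary. Auer and Chiang [14] showed that logarithmic stochastic regret rules out $\tilde O(\sqrt T)$ regret against adaptive adversaries when the maximum is taken inside the expectation.

Theorem 2 uses an adaptive adversary, as in the model of [11, 12]. We do not determine the minimax constant for oblivious adversaries, for fixed $K$, or for anytime learners. The constant $C'$ from our proof is very large, and we make no claim about short horizons.

### 1.4 The ideas

Tsallis-INF keeps an importance-weighted estimate $L$ of how far each arm lags behind. Suppose we pull an arm with probability $1/(\lambda L)$ and centre its estimator at $b\approx\mu^*$. A pull with reward $x$ then changes the lag by
$$L\ \longmapsto\ L\,\big(1+\lambda(b-x)\big).$$
So the lag behaves like the wealth of a gambler who bets against the arm. The adversarial analysis needs little more than that this gambler is never ruined, which leaves us free to choose $\lambda$.

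We choose Kelly's growth-optimal bet [15]. By the duality formula of Honda and Takemura, its growth rate per pull is exactly $\mathcal K_a$. The estimates are unbiased, so the expected lag is $O(T)$. There can therefore be only about $\log T/\mathcal K_a$ pulls. The resulting sampling probabilities resemble those of the MED policy [16], but they come from unbiased estimates and remain meaningful against an adversary.

The constant $1$ in the upper bound comes from a learning rate that *increases* over most of the horizon, so that the fall in the penalty term cancels the variance term. The matching adversary weakens the signal of each arm as the posterior probability that it is best grows.

## 2. The algorithm

Set
$$s_t=10+t/K,\qquad M_t=Ks_t^{0.8},\qquad \psi_t=Ks_t^{0.9},\qquad \varphi_t=2\psi_t+\chi_t,$$
where
$$\chi_t=t/4\quad\text{(anytime)},\qquad \chi_t=\tfrac14\min\{Ks_t^{1.06},\,T+1-t\}\quad\text{(known horizon, }t\le T+1).$$
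We often drop the index $t$. Start with $G_{1,i}=0$. Round $t$ has four steps.

1. **Lags.** Find the unique $u>\max_iG_{t,i}$ with $\sum_i\varphi/(u-G_{t,i})^2=1$. Put $L_i=u-G_{t,i}$ and $q_i=\varphi/L_i^2$. Call arm $i$ *far* if $L_i>M$, and *near* otherwise.

2. **Bets.** Let $b$ be the empirical mean of a most-played arm, with $b_1=1/2$. Let $X_{i,1},\dots,X_{i,n_i}$ be the rewards observed so far from arm $i$. Put $\delta_i=1/\log(8+\min\{n_i,s\})$ and choose
$$\lambda_i\in\operatorname*{arg\,max}_{\delta_i\le\lambda\le1/(1-b+\delta_i)}\ \sum_{k=1}^{n_i}\log\big(1+\lambda(b-X_{i,k})\big).$$

3. **Sampling.** For far arms put
$$p_i=\max\Big\{\frac1{\lambda_iL_i},\ \frac{\psi}{L_i^2}\Big\}.$$
Let $P=\sum_{\rm far}p_i$ and $Q=\sum_{\rm far}q_i$. For near arms put $p_i=q_i(1-P)/(1-Q)$. Draw $A_t\sim p$.

4. **Update.** With $m_i=1/2$ for near arms and $m_i=b$ for far arms, set
$$\hat x_{t,i}=m_i+\mathbf 1\{A_t=i\}\frac{x_{t,i}-m_i}{p_i},\qquad G_{t+1,i}=G_{t,i}+\hat x_{t,i}.$$

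Ties are broken by taking the smallest maximizer. The vector $q$ is the INF distribution of [7, 11], and centring at $1/2$ comes from [9].

### Basic estimates

In Sections 2 and 3, $C$ denotes a universal constant that may change from line to line. We write $\mathbb E_t$ for expectation given rounds $1,\dots,t-1$.

In both versions,
$$2\psi\le\varphi\le\tfrac94Ks^{1.06},\qquad|\varphi_{t+1}-\varphi_t|\le Cs^{0.06},$$
$$0\le\psi_{t+1}-\psi_t\le s^{-0.1},\qquad0\le M_{t+1}-M_t\le s^{-0.2}.$$
Also $1/\log(8+s)\le\delta_i<1/2$.

An arm maximizing $G_{t,i}$ has $q_i\ge1/K$. Its lag is thus at most $\sqrt{K\varphi}\le\frac32Ks^{0.53}\le M$, so it is near and $Q<1$. Moreover,
$$P\le\max\{s^{-0.8}\log(8+s),\,s^{-0.7}\}\le\min\{\tfrac12,\,Cs^{-0.7}\},\qquad Q\le K\varphi/M^2\le Cs^{-0.54}.$$
So $p$ is a probability vector, and near arms have $p_i\ge(1-P)q_i\ge q_i/2$. Consequently, for all arms,
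$$\|p-q\|_1\le Cs^{-0.54},\qquad p_i\ge\psi/L_i^2,\qquad|\hat x_i|\le1+L_i^2/\psi.\tag{2}$$
By induction, the estimates are bounded for each fixed $t$. They satisfy $\mathbb E_t[\hat x_t\mid x_t]=x_t$ and $\mathbb E_t|\hat x_{t,i}|\le2$.

For a far arm, define the *effective bet*
$$\beta_i=\frac1{p_iL_i}=\min\{\lambda_i,\,L_i/\psi\}\le1/\delta_i.$$
For $0\le\lambda\le1/(1-b+\delta_i)$ and $x\in[0,1]$,
$$1+\lambda(b-x)\ge\frac{\delta_i}{1-b+\delta_i}\ge\frac{2\delta_i}3.\tag{3}$$
Put $L_i^+=L_i+\frac12-\hat x_i$ for every arm. A far arm has $\delta_iL_i\ge2K\ge4$, so
$$L_i^+=L_i\big(1+\mathbf 1\{A_t=i\}\beta_i(b-x_{t,i})\big)+\tfrac12-b\ \ge\ \delta_iL_i/2.\tag{4}$$

Finally, define the potential
$$U_t=u+\sum_i\frac\varphi{L_i}=\min_{v>\max_i G_{t,i}}\Big\{v+\sum_i\frac{\varphi}{v-G_{t,i}}\Big\}=\max_{w}\Big\{\langle w,G_t\rangle+2\sqrt\varphi\sum_i\sqrt{w_i}\Big\},\tag{5}$$
where $w$ ranges over probability vectors. Both equalities follow by summing $w_i(v-G_{t,i})+\varphi/(v-G_{t,i})\ge2\sqrt{\varphi w_i}$, which is tight at $(v,w)=(u,q)$. In particular,
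$$\max_iG_{t,i}\le u_t\le U_t\le\max_iG_{t,i}+2\sqrt{K\varphi_t}.\tag{6}$$

## 3. Adversarial rewards: proof of Theorem 1(b)

Let $\Lambda_t=\sum_i1/L_i=\sum_i\sqrt{q_i/\varphi}$. By Cauchy–Schwarz, $\Lambda_t\le\sqrt{K/\varphi_t}\le s_t^{-0.45}$.

**Lemma 3.** In every environment,
$$\mathbb E_tU_{t+1}-U_t\le\langle p_t,\mathbb E_tx_t\rangle+\big(\tfrac14+\chi_{t+1}-\chi_t\big)\Lambda_t+Cs_t^{-0.53}.$$

*Proof.* Condition on the past and on $x_t$. Put $y_i=\hat x_i-\frac12$, so that $L_i^+=L_i-y_i$.

For a near arm, $|y_i|\le1/(2p_i)\le L_i^2/\varphi\le L_is^{-0.1}/2$ and $\mathbb Ey_i^2\le1/(4p_i)$. Hence $L_i^+>0$ and
$$\mathbb E\frac{q_iy_i^2}{L_i^+}\le\frac1{4L_i(1-P)(1-s^{-0.1}/2)}\le\frac{1/4+Cs^{-0.1}}{L_i}.$$
For a far arm, $\mathbb Ey_i^2\le3/p_i$, so (4) gives
$$\mathbb E\frac{q_iy_i^2}{L_i^+}\le\frac{6q_i\beta_i}{\delta_i}\le6q_i\log^2(8+s).$$
By the bounds on $\Lambda$ and $Q$, the sum $\Xi=\sum_iq_iy_i^2/L_i^+$ satisfies $0\le\mathbb E\,\Xi\le\Lambda/4+Cs^{-0.53}$.

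All $L_i^+$ are positive, so we may take $v=u+\frac12$ in the minimum defining $U_{t+1}$. The identity
$$\frac1{L-y}=\frac1L+\frac y{L^2}+\frac{y^2}{L^2(L-y)}$$
then gives
$$U_{t+1}\le U_t+(\varphi_{t+1}-\varphi_t)\Lambda+\frac12+\frac{\varphi_{t+1}}{\varphi_t}\big(\langle q,y\rangle+\Xi\big).$$
Here $\mathbb E\langle q,y\rangle=\langle q,x_t\rangle-\frac12$ and $|\varphi_{t+1}/\varphi_t-1|\le Cs^{-0.84}$. Also $2(\psi_{t+1}-\psi_t)\Lambda\le2s^{-0.55}$. Use (2) to replace $\langle q,x_t\rangle$ by $\langle p,x_t\rangle$, and average over $x_t$. ∎

If $T<K$, then $R_T\le T\le\sqrt{KT}$, so assume $T\ge K$. We have $U_1=2\sqrt{K\varphi_1}\le CK$ and $\sum_{t\le T}s_t^{-0.53}\le CK^{0.53}T^{0.47}$. For each arm, $\mathbb EU_{T+1}\ge\mathbb EG_{T+1,i}=\mathbb E\sum_tx_{t,i}$. Summing Lemma 3 yields
$$R_T\le\mathbb E\sum_{t=1}^T\big(\tfrac14+\chi_{t+1}-\chi_t\big)\Lambda_t+CK^{0.53}T^{0.47}.\tag{7}$$

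**Anytime version.** The summand is at most $\frac12\sqrt{4K/t}$, so the sum is at most $2\sqrt{KT}$.

**Known-horizon version.** The rounds with $Ks_t^{1.06}<T+1-t$ form an initial segment $1,\dots,t^*$, possibly empty. For $t>t^*$ we have $\chi_{t+1}-\chi_t=-\frac14$, and the summand vanishes.

Put $r_t=Ks_t^{0.53}/2$, so that $0\le r_{t+1}-r_t\le1$. For $t\le t^*$ we have $\chi_t=r_t^2/K$, $\chi_{t+1}\le r_{t+1}^2/K$ and $\Lambda_t\le K/r_t$. The summand is therefore at most
$$\frac K{4r_t}+\frac{r_{t+1}^2-r_t^2}{r_t}\le2(r_{t+1}-r_t)+2s_t^{-0.53}.$$
If $t^*\ge1$, the terms $2(r_{t+1}-r_t)$ sum to at most $2r_{t^*}+2\le\sqrt{KT}+2$. The remaining terms are absorbed in the error in (7). ∎

## 4. Stochastic rewards: proof of Theorem 1(a)

Fix a stochastic instance with at least one suboptimal arm. In this section, constants, $O(\cdot)$ bounds and the meaning of "large $t$" are deterministic. They may depend on $K$, the instance and $\kappa$, but not on $T$ or on the version of the algorithm. Sums over $t$ run from $1$ to $T$. Thus
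$$M_t\asymp t^{0.8},\qquad\psi_t\asymp t^{0.9},\qquad\sqrt{K\varphi_t}=O(t^{0.53}),\qquad1/\delta_i=O(\log(1+t)).$$
As usual, the rewards observed from arm $i$ form an initial segment of an i.i.d. sequence with law $\nu_i$.

For a nonempty set $S$ of arms, write $G_t^S=\max_{i\in S}G_{t,i}$. Write $G_t^*$ when $S$ is the set of optimal arms. Unbiasedness, the last formula in (5), and Lemma 3 give
$$\mathbb E_t|G^S_{t+1}-G^S_t|\le C,\qquad\mathbb E_t|U_{t+1}-U_t|\le C,\tag{8}$$
$$\mathbb E_t[G^*_{t+1}-G^*_t]\ge\mu^*,\qquad\mathbb E_t[U_{t+1}-U_t]\le\langle p_t,\mu\rangle+O(t^{-0.39}).\tag{9}$$

We first show that, apart from a bounded expected number of rounds, all suboptimal arms are far and $b$ is close to $\mu^*$. We then count pulls through the growth of the lag.

### 4.1 Two lemmas

Put $H_t=t^{0.81}$ and $J_t=t^{0.75}$. Call arm $i$ *slow* in round $t$ if $L_i\le t^{0.82}$. For large $t$, (2) shows that a slow arm has $|\hat x_i|\le J_t$.

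**Lemma 4 (small jumps).** For large $t$ and every $S$,
$$\max\{G_t^S,G_{t+1}^S\}>u_t-10H_t\quad\Longrightarrow\quad|G^S_{t+1}-G^S_t|\le J_t.$$
Moreover $|U_{t+1}-U_t|\le2J_t$.

*Proof.* An arm that is not slow is far. By (4), both $G_{t,i}$ and $G_{t+1,i}$ are then at most $u_t-10H_t$. So the larger of $G_t^S$ and $G_{t+1}^S$ is attained by a slow arm, whose value at the other time is smaller by at most $J_t$. This proves the implication. The last claim follows by taking $S$ to be all arms and using (6). ∎

**Lemma 5 (negative drift).** Let the real variable $Z_t$ and the event $B_t$ be determined by rounds $1,\dots,t-1$. Suppose that $|Z_1|\le C$, $\mathbb E_t|Z_{t+1}-Z_t|\le C$ and $\sum_t\mathbb P(B_t)\le C$. Suppose also that, for some $c>0$ and all large $t$, the following hold outside $B_t$:

- (i) if the segment from $Z_t$ to $Z_{t+1}$ meets $[-H_t,H_t]$, then $|Z_{t+1}-Z_t|\le4J_t$;
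- (ii) if $Z_t\ge-2H_t$, then $\mathbb E_t[Z_{t+1}-Z_t]\le-c$.

Then $\sum_t\mathbb P(Z_t\ge-M_t)=O(1)$.

*Proof.* Let $f(z,M)=M\log(1+e^{z/M})$ and $\sigma(y)=1/(1+e^{-y})$. With $y=z/M$,
$$\partial_zf=\sigma(y),\qquad0\le\partial_Mf\le(1+|y|)e^{-|y|}\le1.$$
Put $V_t=f(Z_t,M_t)\ge0$ and $y_t=Z_t/M_{t+1}$. In every round, $\mathbb E_tV_{t+1}-V_t\le C$. Now take $t$ large and work outside $B_t$.

The function $(1+y)e^{-y}$ decreases for $y\ge0$. So replacing $M_t$ by $M_{t+1}$ increases $f(Z_t,\cdot)$ by at most
$$Ct^{-0.2}(1+|y_t|)e^{-|y_t|}\le Ct^{-0.1}\sigma(y_t)+t^{-2}.$$
To see this inequality, separate the cases $|y_t|\le t^{0.1}$ and $|y_t|>t^{0.1}$, and use $e^{-|y|}\le2\sigma(y)$.

Next,
$$f(Z_{t+1},M_{t+1})-f(Z_t,M_{t+1})=\sigma(\tilde y)(Z_{t+1}-Z_t),$$
where $\tilde yM_{t+1}$ lies on the segment from $Z_t$ to $Z_{t+1}$. We claim that
$$|\sigma(\tilde y)-\sigma(y_t)|\le Ct^{-0.05}\sigma(y_t)+t^{-2}.$$
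If the segment meets $[-H_t,H_t]$, this follows from (i), because $\log\sigma$ is 1-Lipschitz. Otherwise, both values are within $e^{-H_t/M_{t+1}}\le t^{-2}$ of the same endpoint of $[0,1]$.

If $Z_t\ge-2H_t$ we can apply (ii), and otherwise $\sigma(y_t)\le t^{-2}$. Enlarging $C$ to cover small $t$, we obtain in every round
$$\mathbb E_tV_{t+1}-V_t\le-\tfrac c2\,\sigma(y_t)+Ct^{-2}+C\mathbf 1_{B_t}.$$
Summing gives $\sum_t\mathbb E\sigma(y_t)=O(1)$. Finally, $Z_t\ge-M_t$ implies $\sigma(y_t)\ge\sigma(-1)$. ∎

### 4.2 Almost all rounds are regular

Call round $t$ *regular* if all suboptimal arms are far and $|b_t-\mu^*|\le t^{-1/3}$.

**Lemma 6.** The expected number of irregular rounds is $O(1)$.

*Proof.* **Step 1: some optimal arm stays close to the top.** Apply Lemma 5 to $Z_t=U_t-G_t^*-3H_t$, with no exceptional events. The moment condition follows from (8).

For (i), we have $\min\{Z_t,Z_{t+1}\}\le H_t$. Since $U_t\ge u_t$ and $U_{t+1}\ge u_t-2J_t$, this gives $\max\{G_t^*,G_{t+1}^*\}>u_t-10H_t$. Lemma 4 then yields $|Z_{t+1}-Z_t|\le3J_t+3\le4J_t$.

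For (ii), $Z_t\ge-2H_t$ and (6) give $u_t-G_t^*\ge H_t-2\sqrt{K\varphi_t}>M_t$. All optimal arms are then far, and their total probability is at most $P\le\frac12$. By (9), the drift is at most $-\Delta_{\min}/2+O(t^{-0.39})$, where $\Delta_{\min}$ is the smallest positive gap.

The event $B_t=\{G_t^*<u_t-3H_t\}$ implies $Z_t\ge0$. Hence $\sum_t\mathbb P(B_t)=O(1)$.

**Step 2: suboptimal arms are far.** For a suboptimal arm $a$, apply Lemma 5 to $Z_t=G_{t,a}-G_t^*$, with the events $B_t$ just defined. The drift is at most $-\Delta_a$, which gives (ii).

Outside $B_t$, Lemma 4 gives $|G^*_{t+1}-G_t^*|\le J_t$. If the segment meets $[-H_t,H_t]$, then $\max\{G_{t,a},G_{t+1,a}\}\ge u_t-4H_t-J_t$. Lemma 4 then also applies to $S=\{a\}$, which gives (i).

If $a$ is near, then $Z_t\ge G_{t,a}-u_t\ge-M_t$. So the number $\xi_a$ of rounds in which $a$ is near satisfies $\mathbb E\xi_a=O(1)$.

**Step 3: the baseline is accurate.** A most-played arm has at least $(t-1)/K$ pulls before round $t$. If it is a suboptimal arm $a$, then either $\xi_a\ge(t-1)/(2K)$, or far arms have been pulled at least $(t-1)/(2K)$ times.

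The probabilities of the first event sum to at most $1+2K\,\mathbb E\xi_a$. Those of the second are summable by Azuma's inequality, since a far arm is pulled in round $k$ with conditional probability $O(k^{-0.7})$.

By Hoeffding's inequality and a union bound, the probability that some optimal arm has at least $(t-1)/K$ pulls and empirical error above $t^{-1/3}$ is at most $2Kt\exp(-2(t-1)t^{-2/3}/K)$. This is summable too. ∎

### 4.3 Counting pulls

Fix a suboptimal arm $a$ and $0<\kappa<\mathcal K_a$. For $X\sim\nu_a$, define the concave function
$$g_b(\lambda)=\mathbb E\log\big(1+\lambda(b-X)\big).$$
We use the duality formula of Honda and Takemura [4] (see also [5]): if $\mu_a<\mu^*<1$, then
$$\mathcal K_a=\max_{0\le\lambda\le1/(1-\mu^*)}g_{\mu^*}(\lambda).$$
By concavity and $g_{\mu^*}(0)=0$, removing the right endpoint does not change the supremum. If $\mu^*=1$, then $g_{\mu^*}(\lambda)\to\infty$ as $\lambda\to\infty$.

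In either case there is $\lambda^{\circ}>0$ with $\lambda^{\circ}(1-\mu^*)<1$ and $g_{\mu^*}(\lambda^{\circ})>\kappa$. Choose $\lambda_0\in(0,\lambda^{\circ})$ with $\kappa<g_{\mu^*}(\lambda_0)<g_{\mu^*}(\lambda^{\circ})$. By concavity,
$$\lambda_0(1-\mu^*)<1,\qquad g_{\mu^*}(\lambda_0)>\kappa,\qquad g'_{\mu^*}(\lambda_0)>0.\tag{10}$$

Define
$$D_t=G_t^*-G_{t,a},\qquad h_t(z)=\log z-\frac{\lambda_0\psi_t}z,\qquad W_t=h_t\big(\max\{D_t,M_t/2\}\big).$$
The second term of $h_t$ will compensate for rounds in which the effective bet is below $\lambda_0$.

On $[M_t/2,\infty)$ we have $0<h_t'=O(t^{-0.7})$ and $|h_{t+1}-h_t|=O(1)$. By (8), in every round,
$$\mathbb E_tW_{t+1}-W_t\ge-C.\tag{11}$$
From now on, $L,p,\lambda,\beta,\delta,n$ refer to arm $a$ in round $t$.

**Lemma 7.** In a regular round with $t$ large,
$$\mathbb E_tW_{t+1}-W_t\ge p\,\big(\Gamma_t-Ct^{-0.04}\big),\qquad\text{where }\ \Gamma_t=g_b(\beta)+\lambda_0\theta\,g_b'(\beta),\quad\theta=\frac{\psi\beta}L\in(0,1].$$

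*Proof.* Put
$$Y=b-x_{t,a},\qquad\eta=G^*_{t+1}-G_t^*-b,\qquad L'=L+b-\hat x_{t,a}=L\big(1+\mathbf 1\{A_t=a\}\beta Y\big).$$
An arm maximizing $G_{t,i}$ is near, hence optimal. So $\zeta=u_t-G_t^*$ is $O(t^{0.53})$, and Lemma 4 gives $|\eta|\le J_t+1$. We have
$$D_t=L-\zeta,\qquad D_{t+1}=L'-\zeta+\eta.$$
If $a$ is slow, then $L'\ge M_t-J_t-1$. Otherwise (3) gives $L'\ge2\delta L/3\ge M_t$. Therefore $L$, $L'$, $D_t$ and $D_{t+1}$ all exceed $M_{t+1}/2$, and the truncations in $W_t$ and $W_{t+1}$ are inactive. Also $D_{t+1}\ge L'/2\ge\delta L/3$.

*The change from $h_t$ to $h_{t+1}$.* Since $1/L=\beta p\le p/\delta$,
$$h_{t+1}(D_{t+1})-h_t(D_{t+1})\ge-\frac{Ct^{-0.1}}{\delta L}\ge-Ct^{-0.04}p.$$

*The event $A_t\ne a$.* Here $D_{t+1}=D_t+\eta$, and both values are $L(1+O(t^{-0.05}))$. By the mean value theorem,
$$h_t(D_{t+1})-h_t(D_t)\ge h_t'(L)\big(\eta-Ct^{-0.05}|\eta|\big).$$
On the complementary event $A_t=a$, every optimal arm has $\hat x_i\in[0,1]$, so $|\eta|\le1$. By (9),
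$$\mathbb E_t[\eta\,\mathbf 1\{A_t\ne a\}]\ge\mu^*-b-p\ge-Ct^{-1/3}.$$
Moreover $\mathbb E_t|\eta|\le C$ and $h_t'(L)=1/L+\lambda_0\psi/L^2\le(1/\delta+\lambda_0)p$. So this event contributes at least $-Ct^{-0.04}p$ to the expectation.

*The event $A_t=a$.* Here $|\eta|\le1$. Using $h_t'=O(t^{-0.7})$ and $\zeta=O(t^{0.53})$,
$$h_t(D_{t+1})-h_t(D_t)=h_t(L')-h_t(L)+O(t^{-0.17})=\log(1+\beta Y)+\lambda_0\theta\frac Y{1+\beta Y}+O(t^{-0.17}).$$
Given the past, this event has probability $p$ and is independent of $x_t$. It therefore contributes $p(\Gamma_t+O(t^{-0.17}))$. ∎

It remains to bound $\Gamma_t$ from below. By (3), we always have
$$\Gamma_t\ge-C/\delta\ge-C\log(8+n).\tag{12}$$
Let $F$ be the distribution function of $\nu_a$, and let $\hat F_n$ be the empirical distribution function of its first $n$ samples. Call $n$ *accurate* if $n\ge n_0$ and $\|\hat F_n-F\|_\infty\le n^{-1/3}$, where $n_0$ is a constant.

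**Lemma 8.** If $n_0$ is large enough, then $\Gamma_t-Ct^{-0.04}\ge\kappa$ in every regular round with $t$ large and $n$ accurate.

*Proof.* Let $\hat g$ be the empirical version of $g_b$. The bet $\lambda$ maximizes $\hat g$ on $[\delta,1/(1-b+\delta)]$. For $\ell$ in this interval, the function $x\mapsto(b-x)/(1+\ell(b-x))$ is monotone on $[0,1]$. By (3), its total variation is at most $3/\delta$. Integration by parts gives
$$|\hat g'(\ell)-g_b'(\ell)|\le e_n:=3n^{-1/3}\log(8+n).$$
As $n,t\to\infty$, we have $\delta\to0$, $e_n/\delta\to0$ and $b\to\mu^*$. So by (10), for large $n_0$ and $t$:

- $\lambda_0$ lies in the interior of the interval;
- $g_b'(\lambda_0)>0$ and $\hat g'(\lambda_0)>0$;
- $g_b(\lambda_0)\ge\kappa+c$ for a constant $c>0$.

By concavity, $\lambda>\lambda_0$ and $\hat g'\ge0$ on $[\lambda_0,\lambda]$. Hence $g_b'\ge-e_n$ on $[\lambda_0,\lambda]$.

If $\beta\ge\lambda_0$, then $\beta\le\lambda\le1/\delta$ gives
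$$\Gamma_t\ge g_b(\lambda_0)-e_n(1/\delta+\lambda_0).$$
If $\beta<\lambda_0$, then $\beta=L/\psi$, so $\theta=1$. Also $g_b'(\beta)>0$. By concavity,
$$\Gamma_t\ge g_b(\beta)+(\lambda_0-\beta)g_b'(\beta)\ge g_b(\lambda_0).$$
In both cases $\Gamma_t\ge\kappa+c/2$ once $n_0$ is large enough. ∎

Combining (11), (12) and Lemmas 7 and 8, there is a constant $t_0$ such that, in every round,
$$\mathbb E_tW_{t+1}-W_t\ \ge\ \kappa p-C\,\mathbf 1\{t\le t_0\text{ or }t\text{ irregular}\}-Cp\log(8+n)\,\mathbf 1\{n\text{ not accurate}\}.$$
Take expectations and sum over $t$. The first term gives $\kappa\,\mathbb EN_a(T)$. The second gives $O(1)$ by Lemma 6.

In the third term we may replace $p$ by $\mathbf 1\{A_t=a\}$, and then each value of $n$ is counted at most once. By the Dvoretzky–Kiefer–Wolfowitz inequality, its total is at most
$$C\sum_{n\ge0}\log(8+n)\Big(\mathbf 1\{n<n_0\}+2e^{-2n^{1/3}}\Big)=O(1).$$
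Finally, $W_1=O(1)$. Jensen's inequality and (8) give
$$\mathbb EW_{T+1}\le\log\big(\mathbb E|D_{T+1}|+M_{T+1}\big)\le\log T+O(1).$$
Thus $\kappa\,\mathbb EN_a(T)\le\log T+O(1)$, which proves Theorem 1(a). ∎

## 5. The lower bound: proof of Theorem 2

Let $\varepsilon=\max\{K^{-1/3},(K/T)^{1/5}\}$. Since $R^*\ge0$, we may assume $\varepsilon\le1/7$. In particular, $T\ge K$.

**The environments.** Draw a hidden arm $I$ uniformly at random. In round $t$, let $\tau=T+1-t$. Let $\pi=\pi_t$ be the posterior law of $I$ given the earlier actions and observed rewards. Call arm $j$ *active* if $1/(\varepsilon\tau)\le\pi_j\le\varepsilon$, and set
$$\rho_j=\frac{\mathbf 1\{j\text{ active}\}}{\sqrt{\tau\pi_j}},\qquad\text{so that }\rho_j^2\le\varepsilon.$$
Draw the rewards independently, with $x_{t,j}$ Bernoulli of mean $(1+\rho_j)/2$ if $j=I$ and of mean $(1-\rho_j)/2$ otherwise.

Bayes' rule determines $\pi_{t+1}$ from $\pi_t$, $A_t$ and $x_{t,A_t}$, whatever the learner. So the recursion is well defined, and each value of $I$ gives a legitimate adaptive environment. It suffices to bound $\mathbb E\sum_t(x_{t,I}-x_{t,A_t})$ from below, because some value of $I$ does at least as well as this average.

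We track $\Phi_t=\sum_j\sqrt{\pi_{t,j}}$. This potential is familiar from Bayesian *upper* bounds [17, 9]. In the next two paragraphs, expectations are conditional on the learner's observations and on $A_t=a$. Under this conditioning, $I$ has law $\pi$.

**Regret in one round.** The arms with $\pi_j>\varepsilon$ contribute at most $\varepsilon^{-1/2}$ to $\Phi_t$. The arms with $\pi_j<1/(\varepsilon\tau)$ contribute at most
$$\min\{\sqrt K,\ K/\sqrt{\varepsilon\tau}\}\le K^{3/4}(\varepsilon\tau)^{-1/4}.$$
Put $\omega_\tau=\varepsilon^{-1/2}+K^{3/4}(\varepsilon\tau)^{-1/4}$. Then
$$\mathbb E[x_{t,I}-x_{t,a}]=\frac12\sum_j\pi_j\rho_j+\frac{(1-2\pi_a)\rho_a}2\ \ge\ \frac{1-2\varepsilon}2\Big(\frac{\Phi_t}{\sqrt\tau}+\rho_a\Big)-\frac{\omega_\tau}{2\sqrt\tau}.\tag{13}$$

**Information in one round.** The observed sign $2x_{t,a}-1$ has mean $v=\rho_a(2\pi_a-1)$. Given $I=j$, it has mean $v_j$, where $v_a=\rho_a$ and $v_j=-\rho_a$ for $j\ne a$. Bayes' rule gives
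$$\frac{\mathbb E\sqrt{\pi_{t+1,j}}}{\sqrt{\pi_j}}=\frac{\sqrt{(1+v_j)(1+v)}+\sqrt{(1-v_j)(1-v)}}2=\cos\frac{\arcsin v_j-\arcsin v}2\ \ge\ 1-\frac{(v_j-v)^2}{8(1-\varepsilon)}.$$
The last step uses $|v|,|v_j|\le\sqrt\varepsilon$. Now $|v_a-v|\le2\rho_a$, and $|v_j-v|=2\rho_a\pi_a$ for $j\ne a$. Hence
$$\Phi_t-\mathbb E\Phi_{t+1}\le\frac{\rho_a^2\big(\sqrt{\pi_a}+\pi_a^2\Phi_t\big)}{2(1-\varepsilon)}\le\frac1{2(1-\varepsilon)}\Big(\frac{\rho_a}{\sqrt\tau}+\frac{\varepsilon\Phi_t}\tau\Big).$$
Let $\Psi_t=(\sqrt{\tau+1}-1)\Phi_t$, so that $\Psi_{T+1}=0$ and $\Psi_1\ge\sqrt{KT}-\sqrt K$. Then
$$\Psi_t-\mathbb E\Psi_{t+1}=(\sqrt{\tau+1}-\sqrt\tau)\,\Phi_t+(\sqrt\tau-1)(\Phi_t-\mathbb E\Phi_{t+1})\le\frac1{2(1-\varepsilon)}\Big(\frac{\Phi_t}{\sqrt\tau}+\rho_a\Big).\tag{14}$$

**Conclusion.** The same expression appears in (13) and (14). Since $(1-2\varepsilon)(1-\varepsilon)\ge1-3\varepsilon$, every choice of arm incurs expected regret at least
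$$(1-3\varepsilon)(\Psi_t-\mathbb E\Psi_{t+1})-\frac{\omega_\tau}{2\sqrt\tau}.$$
Take expectations and sum over $t$, using $\sum_{\tau\le T}\tau^{-1/2}\le2\sqrt T$ and $\sum_{\tau\le T}\tau^{-3/4}\le4T^{1/4}$. This gives
$$\frac{R^*(K,T)}{\sqrt{KT}}\ge1-3\varepsilon-\frac1{\sqrt T}-\frac1{\sqrt{\varepsilon K}}-2\Big(\frac K{\varepsilon T}\Big)^{1/4}.$$
Each of $T^{-1/2}$, $(\varepsilon K)^{-1/2}$ and $(K/(\varepsilon T))^{1/4}$ is at most $\varepsilon$. So the right side is at least $1-7\varepsilon$. ∎

The Corollary follows from Theorems 1 and 2 together with (1).
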